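\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\len}{len}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\title[Quasisymmetric embeddings into CLP spaces]{Quasisymmetric embeddings into CLP spaces up to the conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conformal dimension of a combinatorially Loewner (CLP) space is always accounted for by products. If the conformal dimension is $Q$, then the space contains quasisymmetric copies of $C\times[0,1]$, with $C$ an Ahlfors regular Cantor set, whose dimensions are arbitrarily close to $Q$. This applies to the Sierpi\'nski carpet, and it shows that Gromov's round tree bound is sharp for hyperbolic groups with CLP boundary.

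If $Q>2$, or if the space is a quasiself-similar Menger curve, then it contains a quasisymmetric copy of \emph{every} compact space of Nagata dimension one and conformal Assouad dimension less than $Q$. For the Menger sponge this is a quasisymmetric form of Menger's universality theorem, with the optimal threshold. It also shows that these spaces contain Loewner spaces of almost full conformal dimension. Both proofs rest on converting a lower bound for the discrete modulus into an optimal number of separated curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the subsets which are responsible for the conformal dimension of a space. We begin with the relevant class of maps.

\begin{definition}
An injective map $f:Z\to X$ between metric spaces is a \emph{quasisymmetric embedding} if there is a homeomorphism $\eta:[0,\infty)\to[0,\infty)$ such that
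\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\leq \eta\left(\frac{d(x,y)}{d(x,z)}\right)\qquad\text{whenever } x\neq z.
\]
We then call $f(Z)$ a quasisymmetric copy of $Z$.
\end{definition}

Taking the infimum of the Hausdorff dimension, or of the Assouad dimension, over all quasisymmetric copies of $X$ gives the conformal dimensions $\dim_{CH}(X)\leq\dim_{CA}(X)$. Neither can decrease from a space to one in which it embeds quasisymmetrically. The most familiar way to bound them from below is therefore to embed the following example.

\begin{example}\label{ex:product}
For integers $V,K\geq2$ let $C_{V,K}=\{1,\dots,V\}^{\N}$, where two sequences are at distance $K^{-n}$ if their longest common prefix has length $n$. The product $C_{V,K}\times[0,1]$ is Ahlfors regular, and its segments form a family of positive modulus. By results of Pansu and Tyson \cite{Pan,Tys},
\[
\dim_{CH}(C_{V,K}\times[0,1])=\dim_{CA}(C_{V,K}\times[0,1])=1+\frac{\log V}{\log K}.
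\]
This product is the boundary of a regular \emph{round tree} in the sense of Gromov \cite{Gro}. Embedded round trees give lower bounds for random groups and for many Coxeter groups; see \cite{HM} and its references.
\end{example}

There is no evident reason for this method to be sharp. The Sierpi\'nski carpet visibly contains a product of dimension $1+\log2/\log3$, but Kwapisz showed that its conformal dimension is larger \cite{Kwa}. Exact descriptions of the conformal dimension use discrete moduli instead \cite{KL,Car}. By this route Eriksson-Bique \cite{EB} proved that
\begin{equation}\label{eq:EB}
\dim_{CH}(X)=\dim_{CA}(X)=Q
\end{equation}
for every $Q$-combinatorially Loewner, or \emph{$Q$-CLP}, space $X$. These spaces are defined in Definition \ref{def:clp}. They include the Sierpi\'nski carpet, the Menger sponge, all compact $Q$-regular Loewner spaces with $Q>1$, and many boundaries of Coxeter groups \cite{BK}. Our first theorem says that in all of them the method of Example \ref{ex:product} loses nothing.

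\begin{theorem}\label{thm:product}
Let $X$ be a $Q$-CLP space. For every $P<Q$ there are $V,K\geq2$ with $1+\log V/\log K>P$ and a quasisymmetric embedding
\[
C_{V,K}\times[0,1]\longrightarrow X.
\]
\end{theorem}

This gives a geometric reason for the lower bound in \eqref{eq:EB}. When curves in $X$ have room to pass each other, much more is true. To state the result we need a quantitative version of topological dimension one.

\begin{definition}\label{def:nagata}
A metric space $Z$ has \emph{Nagata dimension at most one}, written $\dim_N(Z)\leq1$, if there is $c\geq1$ with the following property. For each $t>0$ the space has a cover by sets of diameter at most $ct$, such that no set of diameter at most $t$ meets more than two of them.
\end{definition}

This property is a quasisymmetric invariant \cite{LS}. A space has the \emph{disjoint arcs property} if any two paths in it can be uniformly approximated by paths with disjoint images. Every space homeomorphic to the Menger curve has this property \cite{Bes}.

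\begin{theorem}\label{thm:universal}
Let $X$ be a $Q$-CLP space. Assume that $Q>2$, or that $X$ is quasiself-similar and has the disjoint arcs property. Then every compact metric space $Z$ with
\[
\dim_N(Z)\leq1\qquad\text{and}\qquad\dim_{CA}(Z)<Q
\]
embeds quasisymmetrically into $X$.
\end{theorem}

Menger proved that his sponge contains a homeomorphic copy of every compact metric space of topological dimension one. Theorem \ref{thm:universal} gives the quasisymmetric counterpart.

\begin{corollary}\label{cor:menger}
Let $Q$ be the conformal dimension of the standard Menger sponge, and let $Z$ be a compact metric space with $\dim_{CA}(Z)\neq Q$. Then $Z$ embeds quasisymmetrically into the sponge if and only if $\dim_N(Z)\leq1$ and $\dim_{CA}(Z)<Q$.
\end{corollary}

One motivation of \cite{EB} was Kleiner's question \cite{Kle} of whether self-similar CLP spaces are quasisymmetric to Loewner spaces. Anttila and Eriksson-Bique have since shown that the answer is negative in general \cite{AEB1,AEB2}. The next corollary recovers a positive statement, at the price of passing to a subset and losing arbitrarily little dimension.

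\begin{corollary}\label{cor:loewner}
Let $X$ be as in Theorem \ref{thm:universal}. For a dense set of $P\in(1,Q)$, the space $X$ contains a quasisymmetric copy of an Ahlfors $P$-regular $P$-Loewner space.
\end{corollary}

\begin{corollary}\label{cor:groups}
Let $G$ be a hyperbolic group whose boundary is $Q$-CLP.
\begin{enumerate}
\item $Q$ is the supremum of the conformal dimensions of the boundaries of the regular round trees which embed quasi-isometrically into $G$.
\item Suppose that $Q>2$ or that $\partial G$ is a Menger curve. Then every non-elementary hyperbolic group whose boundary has topological dimension at most one and conformal dimension less than $Q$ embeds quasi-isometrically into $G$.
\end{enumerate}
\end{corollary}

Neither theorem extends to dimension exactly $Q$ in general. Indeed, a subset of $[0,1]^n$, $n\geq2$, of Nagata dimension at most one is porous, and so has Assouad dimension less than $n$. We do not decide the borderline case for the sponge.

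The closest earlier result to Theorem \ref{thm:product} is due to Mackay \cite{Mac10}. He constructed a Cantor family of curves in every complete, doubling, annularly linearly connected space by repeatedly splitting arcs in two. This shows that the conformal dimension exceeds one, by an amount which depends on the doubling and connectivity constants. Hume and Mackay \cite{HM} used the same method to find round trees in hyperbolic groups. On the side of Theorem \ref{thm:universal}, Cheeger and Eriksson-Bique \cite{CEB} embedded certain Loewner carpets quasisymmetrically into the plane by drawing their approximating graphs one after another. We also construct our embeddings one scale at a time. The new point is that we reach the conformal dimension of the target, without knowing its value and without assuming that it is attained.

Here is the idea of the proof. Consider a tube in $X$ made of $m$ consecutive balls. We show that it contains $V$ separated curves, each of which is covered by about $mV^{1/(Q-1)}$ balls that miss the other curves. We call such a family a \emph{cable}. To find it, we cover the tube by dyadic cubes and subdivide any small family of cubes which blocks the tube. Each subdivision forces all crossing curves to meet one more cube. The lower bound for the modulus gives a crossing curve which meets few cubes, so the process stops early. When it stops, a version of Menger's disjoint paths theorem gives the cable. The cubes have very different sizes, so it is essential that the modulus estimate holds for covers which are not at a single scale. For this we use the push-down argument of \cite{EB}.

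We then replace tubes by cables again and again. Consecutive cables must be joined, and we do so by soft arguments whose cost is large but independent of $m$. If all tubes are kept long, this cost is negligible, and the exponent $1/(Q-1)$ survives the iteration.

\subsection{Outline}
Section \ref{sec:notation} fixes terminology and gives a criterion for a sequence of drawings of graphs to converge to a quasisymmetric embedding. Cables are constructed in Section \ref{sec:cables}. Theorem \ref{thm:product} is proved in Section \ref{sec:products}. Theorem \ref{thm:universal} and the corollaries are proved in Section \ref{sec:universal}, which is independent of Section \ref{sec:products}.

\section{Notation and basic properties}\label{sec:notation}

\subsection{Basic terminology}
Balls $B(x,t)$ are open. A curve is a continuous image of $[0,1]$, and may be a point. A connected finite union of curves is a curve, and any two of its points can serve as its endpoints. A space is \emph{LLC} with constant $L\geq1$ if any two points $x,y$ lie on a curve of diameter at most $Ld(x,y)$. A compact space is \emph{quasiself-similar} if each of its balls admits an $\eta$-quasisymmetry onto an open subset of diameter at least $c$, where $\eta$ and $c>0$ do not depend on the ball.

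We write $a\lesssim b$ if $a\leq Cb$, where $C$ depends only on $X$. Further dependence is indicated as in $C(V)$.

\subsection{The combinatorial Loewner property}
Let $\cU_k$ be the family of balls of radius $2^{1-k}$ centered on a maximal $2^{-k}$-separated subset of $X$. For $\rho:\cU_k\to[0,\infty)$ put
\[
\len_\rho(\gamma)=\sum_{U\cap\gamma\neq\emptyset}\rho(U).
\]
The discrete modulus $\Mod_{Q,k}$ of a curve family is the infimum of $\sum_U\rho(U)^Q$ over those $\rho$ which give length at least one to each curve of the family. It is monotone and subadditive. We write $\Mod_{Q,k}(E,F)$ for the modulus of the curves joining $E$ to $F$. The following definition comes from \cite{BK}, in the form used in \cite{EB}.

\begin{definition}\label{def:clp}
Let $Q>1$. A compact, doubling, LLC space $X$ with more than one point is \emph{$Q$-CLP} if there are increasing functions $\phi,\psi:(0,\infty)\to(0,\infty)$, with $\psi(t)\to0$ as $t\to0$, such that
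\begin{enumerate}
\item $\Mod_{Q,k}(E,F)\geq\phi\big(\min\{\diam E,\diam F\}/d(E,F)\big)$ for all disjoint continua $E,F$ of diameter at least $2^{-k}$;
\item $\Mod_{Q,k}(\overline{B(x,t)},X\setminus B(x,R))\leq\psi(t/(R-t))$ whenever $2^{-k}\leq t<R$.
\end{enumerate}
\end{definition}

From now on $X$ is a $Q$-CLP space with $\diam X=1$ and LLC constant $L$. We need two standard consequences of the definition.

\begin{lemma}\label{lem:local}
There is $\Lambda\geq100$ such that the following hold for all $x\in X$ and $0<t\leq1/100$.
\begin{enumerate}
\item Let $2^{-k}\leq t$ and $\rho:\cU_k\to[0,\infty)$. Any two continua in $B(x,20t)$ of diameter at least $t$ are joined by a curve $\gamma\subset B(x,\Lambda t)$ with
\[
\len_\rho(\gamma)^Q\lesssim\sum_{U\cap B(x,\Lambda t)\neq\emptyset}\rho(U)^Q.
\]
\item Any two points of $B(x,2t)\setminus B(x,t)$ are joined by a curve in $B(x,\Lambda t)\setminus B(x,t/\Lambda)$.
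\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the continua meet, use a constant curve. Otherwise the curves joining them have modulus at least $\phi(1/40)$, and those which leave $B(x,\Lambda t)$ have modulus at most $\psi(20/(\Lambda-20))$. For large $\Lambda$ the remaining curves have modulus at least $\phi(1/40)/2$. Test this modulus with multiples of the restriction of $\rho$ to the sets which meet $B(x,\Lambda t)$.

(2) From each of the two points run a curve until it reaches distance $t/4$. If these curves meet, we are done. Otherwise, for large $k$, the curves joining them have modulus at least $\phi(1/16)$. Those which meet $B(x,t/\Lambda)$ or leave $B(x,\Lambda t)$ have modulus at most $\psi(2/(\Lambda-2))+\psi(3/(\Lambda-3))$, which is smaller when $\Lambda$ is large.
\end{proof}

\subsection{Gauges and tubes}
We work at a scale which varies from point to point. A \emph{gauge} is a $\frac1{100}$-Lipschitz function $r:X\to(0,\frac1{100}]$. On $B(x,50r(x))$ its values lie between $r(x)/2$ and $2r(x)$. For $E\subset X$ put
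\[
E(r)=\bigcup_{x\in E}B(x,r(x)),
\]
and let $N(E,r)$ be the least number of balls $B(x,r(x))$, $x\in X$, which cover $E$. By doubling, $N(E(r),r)\lesssim N(E,r)$. Also $N(E,r')\leq C(\epsilon)N(E,r)$ for every gauge $r'$ with $r'\geq\epsilon r$ on $E$.

Compact sets $E,F$ are \emph{$r$-separated} if $E(r)\cap F(r)=\emptyset$. This holds if $d(x,y)\geq3r(x)$ for all $x\in E$ and $y\in F$. Conversely, it implies that
\begin{equation}\label{eq:sep}
d(y,y')\geq r(y)/3\qquad\text{for all } y\in\overline{E(r/2)},\ y'\in\overline{F(r/2)}.
\end{equation}

The next lemma is a variable scale version of a construction of Mackay \cite{Mac08}. For a gauge $r$ write $O_x=B(x,r(x)/(20L))$.

\begin{lemma}\label{lem:net}
There are $D\in\N$ and $\delta\in(0,1)$ with the following property. For every gauge $r$ there are a finite set $\cN\subset X$ and curves $T_x\subset B(x,r(x)/2)$, $x\in\cN$, such that
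\begin{enumerate}
\item the balls $O_x$, $x\in\cN$, cover $X$, and $T_x$ meets $T_y$ whenever $O_x$ meets $O_y$;
\item each ball $B(z,r(z))$ meets at most $D$ of the balls $B(x,r(x))$, $x\in\cN$;
\item any two of the curves $T_x$ either meet or are $\delta r$-separated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cN$ be a maximal set whose distinct points satisfy $d(x,y)\geq\min\{r(x),r(y)\}/(20L)$. Then the balls $O_x$ cover $X$, and (2) follows from doubling.

Define the curves one at a time. Begin $T_x$ with curves of diameter at most $r(x)/5$ from $x$ to each $y\in\cN$ with $O_y\cap O_x\neq\emptyset$. This gives (1). While some previously defined $T_y$ is disjoint from $T_x$ and within distance $r(x)/(4LD)$ of it, add to $T_x$ a curve of diameter at most $r(x)/(4D)$ which joins it to $T_y$. By (2) and induction, this happens at most $D$ times and $T_x$ stays inside $B(x,r(x)/2)$. Now (3) holds with $\delta=1/(20LD)$.
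\end{proof}

Put $\cN(E)=\{x\in\cN:O_x\cap E\neq\emptyset\}$, and regard it as a graph in which $x,y$ are adjacent when $T_x$ meets $T_y$. This graph has degree at most $D$ and at most $DN(E,r)$ vertices. It is connected if $E$ is connected. For each $x\in\cN(E)$ we have $T_x\subset B(y,r(y))$ for some $y\in E$.

The constants $\delta$ and $\omega:=\delta/(100L)$ are fixed for the rest of the paper.

\begin{definition}
A \emph{tube} for the gauge $r$ is a sequence of curves $T_1,\dots,T_m$, called \emph{cells}, with the following properties. Each cell lies in a ball $B(x,r(x))$. Consecutive cells meet, and all other pairs of cells are $\delta r$-separated.
\end{definition}

\begin{lemma}\label{lem:tube}
Let $r$ be a gauge, and let $E_1,\dots,E_n$ be continua, each of which meets the next. Then there are a tube $T_1,\dots,T_m$ for $r$ and labels $1=a_1\leq\dots\leq a_m=n$, such that each $T_i$ lies in a ball $B(y,r(y))$ with $y\in E_{a_i}$, and each label $a$ is used $\lesssim N(E_a,r)$ times.
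\end{lemma}

\begin{proof}
Consecutive graphs $\cN(E_a)$ share a vertex. Concatenate simple paths in $\cN(E_1),\dots,\cN(E_n)$, keeping both copies of each common endpoint, and label each term by the index of its path. Start at the first term. Repeatedly jump to the last term whose curve meets the current curve, until the final term is reached. The curves visited form the required tube.
\end{proof}

\subsection{Drawings of graphs}
We write $|a-b|\in[0,\infty]$ for the distance between two vertices of a graph.

\begin{definition}
A \emph{drawing} of a finite graph $G$, with gauge $r$ and size $M$, assigns to each vertex $a$ a curve $D_a\subset X$ with $N(D_a,r)\leq M$. We require that the curves of adjacent vertices meet, and that those of distinct non-adjacent vertices are $r$-separated.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $Z$ be a metric space with $\diam Z\leq1$, and let $0<h<1\leq A$. For $n\geq0$ let $G_n$ be a graph with a drawing of gauge $r_n$ and size $A$. Suppose that there are maps $a_n:Z\to G_n$ and $p:G_{n+1}\to G_n$ such that, for all $b,b'\in G_{n+1}$ and $z,z'\in Z$,
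\begin{enumerate}
\item $r_n/A\leq r_{n+1}\leq r_n/4$, and $D_b\subset\bigcup\{D_a(r_n/4):|a-p(b)|\leq A\}$;
\item $|p(b)-p(b')|\leq\frac12|b-b'|+A$, and $|p(a_{n+1}(z))-a_n(z)|\leq A$;
\item $d(z,z')\leq Ah^n(1+|a_n(z)-a_n(z')|)$, and $|a_n(z)-a_n(z')|\leq A$ whenever $d(z,z')\leq h^n$.
\end{enumerate}
Then $Z$ embeds quasisymmetrically into $X$, with $\eta(t)=C\max\{t^{\alpha},t^{1/\alpha}\}$ for some $C,\alpha>0$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $A$ and $h$. Let $E_n(z)=\bigcup\{D_a:|a-a_n(z)|\leq6A\}$. Any two points of $E_n(z)$ are linked by a chain of boundedly many balls $B(x,r_n(x))$. Hence the values of $r_n$ on $E_n(z)$ are comparable, and they bound its diameter up to a constant.

If $|b-a_{n+1}(z)|\leq6A$, then $|p(b)-a_n(z)|\leq5A$ by (2). So (1) gives $E_{n+1}(z)\subset E_n(z)(r_n/4)$. It follows that the closures of the sets $E_n(z)(r_n/2)$ decrease to a point $f(z)$. Put $t_n(z)=r_n(f(z))$.

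If $d(z,z')\leq h^n$, then $E_n(z)$ meets $E_n(z')$, and so $d(f(z),f(z'))\lesssim t_n(z)$. If $d(z,z')>A(12A+2)h^n$, then $|a_n(z)-a_n(z')|>12A+1$. In this case $E_n(z)$ and $E_n(z')$ are $r_n$-separated, and \eqref{eq:sep} gives $d(f(z),f(z'))\geq t_n(z)/3$.

We have $1/A\leq t_{n+1}(z)/t_n(z)\leq1/4$. Therefore $d(f(z),f(z'))$ is comparable to $t_n(z)$ when $h^{n+1}<d(z,z')\leq h^n$. Applying this to two pairs with the same first point, and using the bounds on $t_{n+1}/t_n$ once more, proves the claim.
\end{proof}

\section{Cables}\label{sec:cables}

\subsection{Curves which meet few cubes}
Fix a system of dyadic cubes in $X$; see for example \cite{HK}. We use only the following properties. The cubes of generation $k\geq0$ partition $X$ and refine those of the previous generation. A cube $I$ of generation $k$ has diameter at most $\ell(I):=2^{-k}$. Each ball of radius $2^{-k}$ meets $\lesssim1$ cubes of generation $k$. Cubes of different generations are regarded as distinct.

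Given a tube $T_1,\dots,T_m$ for $r$, let $\Omega_i$ be the component of $T_i(\omega r/2)$ which contains $T_i$. It is open and path connected. A \emph{window} is an interval of indices $J=\{a,\dots,b\}$. A \emph{crossing} of $J$ is a curve in $\bigcup_{i\in J}\Omega_i$ which meets $\Omega_a$ and $\Omega_b$. Since only consecutive sets $\Omega_i$ meet, a crossing of $J$ contains a crossing of every smaller window.

\begin{lemma}\label{lem:few}
There is $c_1\in(0,\omega/100)$ with the following property. Let $T_1,\dots,T_m$ be a tube for $r$, and let $\cS$ be a finite family of cubes $I$ with $\ell(I)\leq c_1\inf_Ir$. Then some crossing of $\{1,\dots,m\}$ meets
\[
\lesssim m^{1-1/Q}|\cS|^{1/Q}
\]
cubes of $\cS$.
\end{lemma}

The cubes in $\cS$ may be nested, and they may have any number of different sizes.

\begin{proof}
Let $c=\omega/(20L\Lambda)$, $c_1=c/40$ and $t=cr$. Fix $k$ so large that $100\cdot2^{-k}$ is smaller than $\min t$ and than each $\ell(I)$, $I\in\cS$.

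\emph{Step 1: a weight.} Let $I\in\cS$. Cover the $20\ell(I)$-neighborhood of $I$ by boundedly many balls of radius $\ell(I)/20$, and apply Definition \ref{def:clp}(2) to each of them with $R=\ell(I)/5$. We obtain $\rho_I:\cU_k\to[0,\infty)$ with $\sum\rho_I^Q\lesssim1$, which gives length at least one to every curve of diameter at least $\ell(I)/2$ in this neighborhood. Following \cite[Section 4]{EB}, put $\rho=\max_I\rho_I$. Then $\sum\rho^Q\lesssim|\cS|$.

\emph{Step 2: a short crossing.} Take a maximal subset of $\bigcup T_i$ whose distinct points satisfy $d(y,y')\geq\min\{t(y),t(y')\}$. It has $\lesssim m$ points. By connectedness it contains distinct points $y_1,\dots,y_n$ such that the balls $B(y_j,t(y_j))$ form a chain from $T_1$ to $T_m$. Let $e_j^Q$ be the sum of $\rho(U)^Q$ over the sets $U$ which meet $B(y_j,\Lambda t(y_j))$. By doubling, $\sum e_j^Q\lesssim|\cS|$.

Choose a point at distance $4t(y_j)$ from $y_j$, and from each of these two points run a curve until it reaches distance $t(y_j)$. Apply Lemma \ref{lem:local}(1) to the two curves and keep an initial part of the result. This gives a curve $\alpha_j$ of diameter at least $t(y_j)$, within distance $2t(y_j)$ of $y_j$, with $\len_\rho(\alpha_j)\lesssim e_j$. By the same lemma at the scale $t(y_j)/2$, we can join $\alpha_j$ to $\alpha_{j+1}$ inside $B(y_j,\Lambda t(y_j))$ by a curve of length $\lesssim e_j$.

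Let $\gamma$ be the union of the curves $\alpha_j$ and these connecting curves. The LLC property gives $B(y,\Lambda t(y))\subset\Omega_i$ for all $y\in T_i$, so $\gamma$ is a crossing. By H\"older's inequality,
\[
\len_\rho(\gamma)\lesssim\sum e_j\lesssim m^{1-1/Q}|\cS|^{1/Q}.
\]
Moreover, $\diam\gamma\geq t(z)/2$ for each $z\in\gamma$. Thus $\diam\gamma\geq20\ell(I)$ for each $I\in\cS$ which meets $\gamma$.

\emph{Step 3: counting cubes.} For each $I\in\cS$ which meets $\gamma$, choose $x_I\in I\cap\gamma$ and $x'_I\in\gamma$ with $d(x_I,x'_I)=10\ell(I)$, and assign the radius $\ell(I)$ to both points. Go through all these points in order of increasing radius. Keep a point if its distance from those already kept is at least twice its radius. Let $F$ be the set of points kept.

From a point of $F$ with radius $\ell(I)$, follow $\gamma$ until it reaches distance $\ell(I)/2$. Each of the resulting subcurves has $\rho$-length at least one, and no $U\in\cU_k$ meets two of them. Hence $|F|\leq\len_\rho(\gamma)$.

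It remains to show that $\gamma$ meets $\lesssim|F|$ cubes of $\cS$. List $F$ as $z_1,z_2,\dots$, where each point is as far as possible from its predecessors. Let $g_j$ be the distance from $z_j$ to its predecessors, with $g_1=\infty$. This sequence is non-increasing. Let $I\in\cS$ meet $\gamma$, and put $\ell=\ell(I)$. Each of $x_I,x'_I$ is within $2\ell$ of $F$, and every point of $F$ is within $\ell$ of $\{z_j:g_j>\ell\}$. So the latter set contains two points which are within $13\ell$ of $I$, and whose distance lies between $4\ell$ and $16\ell$. The later of them, $z_j$, satisfies
\[
\ell(I)<g_j\leq16\ell(I),\qquad d(z_j,I)\leq13\ell(I).
\]
For a given $j$, only $\lesssim1$ cubes satisfy these conditions.
\end{proof}

\subsection{Separated curves in a tube}
We use the following induced version of Menger's theorem. It is due to Hendrey, Norin, Steiner and Turcotte \cite{HNST}, and to Gartland, Korhonen and Lokshtanov \cite{GKL}.

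\begin{theorem}\label{thm:induced}
For each $D$ there is $C(D)$ such that the following holds. Let $A,B$ be sets of vertices in a finite graph of degree at most $D$, and let $n\in\N$. Then either some set of at most $C(D)n$ vertices meets all paths from $A$ to $B$, or there are $n$ disjoint paths from $A$ to $B$ with no edge between any two of them.
\end{theorem}

The next proposition is the main estimate of the paper. We call the family of curves in it a \emph{cable}, and its members \emph{strands}.

\begin{proposition}\label{prop:cable}
For each $V\in\N$ there is $\sigma_V\in(0,1)$ with the following property. Let $T_1,\dots,T_m$ be a tube for $r$. Then there are a gauge $s$ with $\sigma_Vr\leq s\leq r$, and $V$ pairwise $s$-separated curves $\gamma\subset\bigcup T_i(\omega r)$, each of which meets $T_1(\omega r)$ and $T_m(\omega r)$ and satisfies
\[
N(\gamma,s)\lesssim mV^{1/(Q-1)}.
\]
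\end{proposition}

It is important that $\sigma_V$ does not depend on $m$, and that the implicit constant does not depend on $V$.

\begin{proof}
Let $\kappa=C_1V$, where the integer $C_1$ depends only on $X$ and is chosen in Step 4. Put $\Omega=\bigcup\Omega_i$. A family of cubes \emph{blocks} a window if every crossing of the window meets one of them.

\emph{Step 1: subdivision.} We maintain a partition of $X$ into cubes, called leaves. The initial leaves are the maximal cubes with $\ell(I)\leq c_1\inf_Ir$. They satisfy $\ell(I)\geq c_1r/3$ on $I$, and each of them meets at most two of the sets $\Omega_i$, with consecutive indices.

Repeat the following step for as long as possible. Find a window $J'$ with $|J'|\leq2\kappa+2$ which is blocked by at most $\kappa$ leaves, all meeting $\bigcup_{i\in J'}\Omega_i$. Replace each of these leaves by its children.

Let $J$ be any window. At any stage, let $n_J$ be the number of steps so far with $J'\subset J$. At most $\kappa n_J$ cubes were subdivided in these steps. Every crossing of $J$ meets at least $n_J$ of them, namely one from each step. Lemma \ref{lem:few} gives $n_J\lesssim|J|^{1-1/Q}(\kappa n_J)^{1/Q}$, that is,
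\begin{equation}\label{eq:steps}
n_J\lesssim|J|\kappa^{1/(Q-1)}.
\end{equation}
Thus the process stops, after creating $\lesssim m\kappa^{Q/(Q-1)}$ cubes. The windows of all steps which affect a given initial leaf lie in one window of length $\lesssim\kappa$. By \eqref{eq:steps}, the number of these steps is bounded in terms of $V$. Hence the final leaves satisfy $\ell(I)\geq\sigma r$ on $I$, where $\sigma=\sigma(V)\in(0,1)$.

\emph{Step 2: no $\kappa$ final leaves block $\{1,\dots,m\}$.} Given at most $\kappa$ leaves, call $i$ free if $\Omega_i$ misses all of them. At most $2\kappa$ indices are not free. List $1$, $m$ and the free indices in increasing order. Two successive entries bound a window of length at most $2\kappa+2$, and this window has a crossing which avoids the given leaves. Join these crossings inside the free sets $\Omega_i$. (If $m=1$, the claim is the stopping condition itself.)

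\emph{Step 3: the gauge.} Define
\[
g(y)=\tfrac1{100}\min\{\ell(I)+d(y,I): I\text{ is a final leaf}\}.
\]
This is a gauge, and $\sigma r\leq100g\leq c_1r$. A leaf which meets $B(y,g(y))$ has $\ell(I)\geq g(y)$, so it contains a cube of side between $g(y)$ and $2g(y)$ which meets this ball. Hence $B(y,g(y))$ meets $\lesssim1$ leaves.

We claim that
\begin{equation}\label{eq:total}
N(\Omega,g)\lesssim m\kappa^{Q/(Q-1)}.
\end{equation}
Let $y\in\Omega$, and let $I$ attain the minimum defining $g(y)$. The initial leaf $I_0\supset I$ has $\ell(I_0)\geq c_1r(y)/4\geq25g(y)$. So some cube $I'$ with $I\subset I'\subset I_0$ satisfies $25g(y)\leq\ell(I')\leq100g(y)$ and $d(y,I')\leq4\ell(I')$. The points $y$ which lead to a given $I'$ are covered by $\lesssim1$ balls $B(x,g(x))$. The cube $I'$ is either one of the $\lesssim m$ initial leaves which meet $\Omega(r)$, or it was created in Step 1. This proves \eqref{eq:total}.

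\emph{Step 4: the strands.} Apply Lemma \ref{lem:net} to $g$, and consider paths from $\cN(\Omega_1)$ to $\cN(\Omega_m)$ in the graph $\cN(\Omega)$. Suppose that a set $S$ of vertices meets all of them. For each crossing $\gamma$ of $\{1,\dots,m\}$, the connected graph $\cN(\gamma)$ contains such a path, so $\gamma$ meets $O_x$ for some $x\in S$. By Step 3, $\lesssim|S|$ leaves block $\{1,\dots,m\}$. By Step 2, $|S|\gtrsim\kappa$.

If $C_1$ is large enough, Theorem \ref{thm:induced} now gives $2V$ disjoint paths with no edges between them. By \eqref{eq:total}, $V$ of them have $\lesssim mV^{1/(Q-1)}$ vertices each. For each of these take the union of its curves $T_x$. These unions have the required properties with $s=\delta g$.
\end{proof}

\section{Products in CLP spaces}\label{sec:products}

\subsection{Joining two cables}
Since $X$ may be planar, we cannot prescribe which strand of one cable is joined to which strand of the next. We only find some matching. The tool is the $n$-arc theorem \cite{Why}: \emph{if $A,B$ are disjoint closed subsets of a Peano continuum, and no set of fewer than $n$ points meets all arcs from $A$ to $B$, then there are $n$ disjoint arcs from $A$ to $B$.} Mackay \cite{Mac14} proved a related quantitative statement.

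\begin{lemma}\label{lem:junction}
For $V\in\N$ and $0<\tau\leq1/(100L)$ there is $\tau'>0$ with the following property. Let $0<t\leq1/100$, and let $T\subset X$ be a continuum of diameter at most $20t$. Let $A_1,\dots,A_V,B_1,\dots,B_V$ be compact subsets of the closed $t$-neighborhood of $T$. Assume that each is at distance exactly $\tau t$ from $T$, and that their mutual distances are at least $10L\tau t$.

Then, after relabeling the sets $B_j$, there are curves $\beta_j$ from $A_j$ to $B_j$ in the $5L\tau t$-neighborhood of $T$, such that the sets $A_j\cup\beta_j\cup B_j$ have mutual distances at least $\tau't$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\tau'\to0$. Divide their metrics by $t$ and pass to a pointed Gromov--Hausdorff limit $Y$, in such a way that the given sets converge. We keep their names, and call the sets $A_j,B_j$ terminals.

The space $Y$ is proper, and any $x,y\in Y$ lie in a continuum of diameter at most $Ld(x,y)$. So $Y$ is locally connected, and its connected open sets are path connected. By Lemma \ref{lem:local}(2), two points at the same small distance $u$ from $y\in Y$ lie in a continuum in $\overline{B(y,\Lambda u)}\setminus\{y\}$. Hence a connected open subset of $Y$ stays connected when finitely many points are removed.

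Let $O$ be the component containing $T$ of the open $3L\tau$-neighborhood of $T$. Since $Y$ is locally compact and locally connected, $\overline O$ lies in a Peano continuum $R$ inside the $4L\tau$-neighborhood of $T$. Each terminal meets $O$. Collapse its intersection with $R$ to a point. The quotient $R'$ is a Peano continuum.

Let $S\subset R'$ have fewer than $V$ points. Then $S$ misses some $A_i$ and some $B_j$. Choose $a\in A_i$ and $b\in B_j$ at distance $\tau$ from $T$. Let $O'$ be the union of the component of $a$ in $B(a,2L\tau)$, the component of $b$ in $B(b,2L\tau)$, and the component of $T$ in its open $\tau$-neighborhood. This is a connected open subset of $O$ which misses all the other terminals. So only finitely many points of $O'$ map into $S$, and some path in $O'$ from $a$ to $b$ avoids them.

The $n$-arc theorem therefore gives $V$ disjoint arcs in $R'$ from $\{A_1,\dots,A_V\}$ to $\{B_1,\dots,B_V\}$. Each contains exactly two terminals, namely its endpoints. Lift the interiors of these arcs to $R$ and take closures. After relabeling, we obtain continua $\beta_j$ from $A_j$ to $B_j$ such that the compact sets $A_j\cup\beta_j\cup B_j$ are disjoint. Approximate $\beta_j$ by fine chains in the rescaled copies of $X$, and fill in the chains using the LLC property. This gives the conclusion of the lemma with a fixed $\tau'$ along a subsequence, which is a contradiction.
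\end{proof}

\subsection{Replacing a tube by many tubes}

\begin{proposition}\label{prop:split}
There is $C_0\geq2$ with the following property. Let $V\geq2$ and $K=\lceil C_0V^{1/(Q-1)}\rceil$. Then there are $A,M\in\N$ and $\sigma>0$ such that the following holds.

Consider finitely many pairwise $\delta r$-separated tubes for a gauge $r$. Suppose that each is divided into more than $4A$ blocks, where a block consists of between $1$ and $M$ consecutive cells. Then there is a gauge $r'$ with $\sigma r\leq r'\leq r/4$, and each old tube gives rise to $V$ new tubes for $r'$, such that
\begin{enumerate}
\item all the new tubes are pairwise $\delta r'$-separated, and are divided into blocks of between $1$ and $M$ cells;
\item each new tube consists, in order, of $K$ blocks for each block of its old tube, except the first $A$ and the last $A$;
\item these $K$ blocks lie in $E(\delta r/4)$, where $E$ is the union of the old blocks at most $A$ places from the given one.
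\end{enumerate}
\end{proposition}

\begin{proof}
We shall choose $m_0\geq10$ and $\theta\in(0,1)$ in terms of $V$, and finally $M$. Let $T_1,\dots,T_m$ be one of the old tubes. We repeatedly use that, by \eqref{eq:sep}, the sets $T_i(\delta r/4)$ of non-consecutive cells, or of cells in different tubes, are at least $\delta r/3$ apart.

\emph{Step 1: long curves.} Call the multiples of $m_0$ in $\{2,\dots,m-1\}$ junction indices. Let $j$ be one of them, and let $t_j$ be the value of $r$ at a point of $T_j$. For $|i-j|\leq1$, join each point of $T_i(\omega r)$ to $T_i$ using the LLC property. The closure of the union of all these curves is a continuum $J_j$ with
\[
\bigcup_{|i-j|\leq1}T_i(\omega r)\subset J_j\subset\bigcup_{|i-j|\leq1}T_i(\delta r/50),\qquad \diam J_j\leq20t_j.
\]
Let $\tau=\sigma_V\delta/(1000L)$, and let $J_j^+$ be the closed $\tau t_j$-neighborhood of $J_j$.

For consecutive junction indices $j<j'$, apply Proposition \ref{prop:cable} to $T_j,\dots,T_{j'}$. Shorten each strand to a curve from $J_j^+$ to $J_{j'}^+$ which meets these two sets only at its endpoints. It then lies in the union of the sets $T_i(\omega r)$ with $j+2\leq i\leq j'-2$.

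If there are cables on both sides of $J_j$, consider the parts of their $2V$ strands within distance $t_j$ of $J_j$. These satisfy the hypotheses of Lemma \ref{lem:junction}, so we can join the strands in pairs. Doing this at all such junctions produces $V$ \emph{long curves} in $\bigcup T_i(\delta r/20)$. The long curves of all the old tubes are pairwise $\sigma_1r$-separated, where $\sigma_1$ depends on $V$ but not on $m_0$.

Each long curve is a chain of pieces $E_1,E_2,\dots$. A piece consists of a strand between two junction indices $j<j'$, together with the following junction curve if there is one. We call $\{j,\dots,j'+1\}$ the window of the piece.

\emph{Step 2: the gauge.} Let $d_2(y)$ be the second smallest of the distances from $y$ to the long curves. Mark the first cell of every old block, and let $F$ be the union of the sets $T_i(\delta r/4)$ over all marked cells. Define
\[
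r'=\min\Big\{\frac{\delta r}{100},\ \frac{d_2}{100},\ \max\Big\{\theta r,\frac{d(\cdot,F)}{100}\Big\}\Big\}.
\]
This is a gauge with $r'\gtrsim\min\{\sigma_1,\theta\}r$. Points $y,y'$ on different long curves satisfy $d(y,y')\geq100r'(y)$.

Let $y\in E_a\cap T_i(\delta r/20)$. If $T_i$ is neither marked nor next to a marked cell, then $r'(y)\gtrsim\sigma_1r(y)$. If in addition $i$ differs by at least $3$ from every junction index, then $r'(y)\gtrsim s(y)$, where $s$ is the gauge of the cable containing $y$. Indeed, the other strands of that cable are at least $s(y)$ away, and the rest of the other long curves is at least $\delta r(y)/3$ away. It follows that
\begin{equation}\label{eq:piece}
N(E_a,r')\leq Cm_0V^{1/(Q-1)}+C(V)+C(V,\theta)f_a.
\end{equation}
Here $C$ depends only on $X$, and $f_a$ is the number of marked cells in or next to the window of $E_a$. Fix $m_0\geq C(V)$, so that the second term can be absorbed in the first. Put $A=3m_0$.

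\emph{Step 3: the new blocks.} Apply Lemma \ref{lem:tube}, with the gauge $r'$, to the pieces of each long curve. The resulting tubes are pairwise $r'$-separated. Assign to each new cell an index $\iota$, in the window of the piece which labels it, such that the cell lies in $T_\iota(\delta r/4)$. Along a new tube, $\iota$ changes by at most one at each step. It starts at a value at most $2m_0+1$ and ends at a value at least $m-2m_0$.

Consider an old block, other than the first $A$ and the last $A$. Let $i$ be its first index, and let $i'$ be the first index of the next block. Associate with it the segment of the new tube which starts with the first cell having $\iota=i$, and ends just before the first cell having $\iota=i'$.

The labels are non-decreasing. So this segment uses only pieces whose windows lie between $i-m_0-1$ and $i'+m_0+1$, which gives (3). There are at most $M/m_0+4$ such pieces, and their numbers $f_a$ have sum $\lesssim m_0$. By \eqref{eq:piece}, the number of cells in the segment is at most
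\[
C'(M+4m_0)V^{1/(Q-1)}+C(V,\theta,m_0),
\]
where $C'\geq1$ depends only on $X$. Put $C_0=2C'$. Once $\theta$ is fixed, this number is at most $KM$ for all large $M$.

The segment also contains a run of cells with $\iota=i$ which joins $T_{i-1}(\delta r/4)$ to $T_{i+1}(\delta r/4)$. These cells lie in $F$, so their diameters are $\lesssim\theta r$. Hence there are $\gtrsim1/\theta$ of them. Choose $\theta$ so that this number is at least $K$, and then choose $M$.

Each segment now has between $K$ and $KM$ cells. Divide it into $K$ blocks of between $1$ and $M$ cells, and discard the two ends of the new tube which belong to no segment.
\end{proof}

\subsection{Proof of Theorem \ref{thm:product}}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $K=\lceil C_0V^{1/(Q-1)}\rceil$. Then $1+\log V/\log K\to Q$ as $V\to\infty$. So it suffices to embed $C_{V,K}\times[0,1]$ for each $V\geq2$.

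Let $A,M$ be as in Proposition \ref{prop:split}. Apply Lemma \ref{lem:tube} to $\{x\},X,\{y\}$, where $x\neq y$, with a small constant gauge $r_0$. The resulting tube has at least $10A$ cells. Keep the first $10A$, regard each as a block, and name the blocks by the unit intervals of $[0,10A]$.

Now apply Proposition \ref{prop:split} repeatedly. After $n$ steps we have a gauge $r_n$ and one tube for each word $w\in\{1,\dots,V\}^n$. Its blocks are named by the $K$-adic intervals $I$ of length $K^{-n}$ in $[c_n,10A-c_n]$, where $c_n=A\sum_{j<n}K^{-j}<2A$. Let $G_n$ be the graph whose vertices are the pairs $(w,I)$, and in which two pairs are adjacent if they have the same word and neighboring intervals. The blocks form a drawing of $G_n$ with gauge $\delta r_n$ and size $\lesssim M$.

Give $Z=C_{V,K}\times[3A,3A+1]$ the maximum metric. Let $a_n(\xi,u)$ consist of the first $n$ letters of $\xi$ and an interval containing $u$. Let $p$ delete the last letter and replace the interval by its parent. After enlarging $A$, condition (1) of Lemma \ref{lem:limit} follows from Proposition \ref{prop:split}, and conditions (2) and (3) follow from the definitions. The lemma gives the embedding.
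\end{proof}

\section{Universality}\label{sec:universal}

\subsection{General position}

\begin{definition}
We say that $X$ has \emph{uniformly disjoint arcs} if for every $\epsilon\in(0,1)$ there is $\epsilon'>0$ with the following property. Whenever $\alpha,\beta$ are curves with $\diam(\alpha\cup\beta)\leq t\leq1$, there are curves $\alpha',\beta'$ with $d(\alpha',\beta')\geq\epsilon't$. Here $\alpha'$ lies in the $\epsilon t$-neighborhood of $\alpha$, its endpoints are within $\epsilon t$ of those of $\alpha$, and the same holds for $\beta'$ and $\beta$.
\end{definition}

\begin{lemma}\label{lem:dap}
Under either hypothesis of Theorem \ref{thm:universal}, the space $X$ has uniformly disjoint arcs.
\end{lemma}

\begin{proof}
Suppose that $Q>2$. Use the constant gauge $r=\epsilon t/100$. Lemma \ref{lem:tube} gives tubes with at most $C(\epsilon)$ cells which run along $\alpha$ and $\beta$ from end to end. Take a cable with $V$ strands in each tube, and let $s_1,s_2$ be their gauges.

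Call a pair of strands $(\gamma_1,\gamma_2)$, one from each cable, bad if $d(\gamma_1,\gamma_2)<\sigma_Vr/10$. For a bad pair, either some $y\in\gamma_1$ satisfies $d(y,\gamma_2)<s_1(y)/10$ and $s_1(y)\leq2s_2(y)$, or the same holds with the indices exchanged. Fix $\gamma_1$ and cover it by $N(\gamma_1,s_1)$ balls $B(x,s_1(x))$. Since the strands $\gamma_2$ are $s_2$-separated, doubling shows that only $\lesssim1$ of them satisfy the first alternative with $y$ in a given ball. By symmetry, the number of bad pairs is at most $C(\epsilon)V^{1+1/(Q-1)}$. As $Q>2$, this is less than $V^2$ for some $V=V(\epsilon)$. A pair which is not bad gives $\alpha'$ and $\beta'$.

Now suppose that $X$ is quasiself-similar and has the disjoint arcs property. By compactness there is a finite list of curves which approximates every curve within $\epsilon/2$, both in Hausdorff distance and at the endpoints. Applying the disjoint arcs property to each pair from this list settles the case $t=1$.

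For general $t$, take $x\in\alpha$ and an $\eta$-quasisymmetry $f$ of $B(x,4t)$ onto an open set of definite diameter. When the metric of the ball is divided by $t$, the maps $f$ and $f^{-1}$ have moduli of continuity which depend only on $X$ \cite[Proposition 10.8]{Hei}. The boundary of the open set $f(B(x,2t))$ lies in the image of $\{y:d(x,y)=2t\}$. By the LLC property, this open set therefore contains a neighborhood of $f(\alpha\cup\beta)$ of definite size. Apply the case $t=1$ to $f(\alpha)$ and $f(\beta)$, with an accuracy depending only on $\epsilon$, and pull the resulting curves back.
\end{proof}

For a finite simple graph $\Gamma$, let $\Gamma^*$ be its barycentric subdivision. A drawing of $\Gamma^*$ thus consists of curves $D_v$ and $D_e$ for the vertices and edges of $\Gamma$.

\begin{lemma}\label{lem:position}
Suppose that $X$ has uniformly disjoint arcs. For $k\in\N$ and $\tau\in(0,1)$ there is $\tau'\in(0,1)$ with the following property. Let $r$ be a gauge and $\Gamma$ a finite simple graph. Choose a point $y_v\in X$ for each vertex $v$, and a curve $\gamma_e$ from $y_v$ to $y_w$ for each edge $e=vw$. Assume that each ball $B(x,r(x))$ meets at most $k$ of these points and curves, counted with multiplicity.

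Then there are curves $D_v\subset B(y_v,\tau r(y_v))$ and $D_e\subset\gamma_e(\tau r)$ such that $D_v$ meets $D_e$ when $v\in e$, and all other pairs are $\tau'r$-separated.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:tube} to $\{y_v\},\gamma_e,\{y_w\}$ with the gauge $\tau r/(100L)$, and join the ends of the tube to $y_v$ and $y_w$. In this way we replace $\gamma_e$ by a concatenation of at least three \emph{segments} in $\gamma_e(\tau r/10)$, each of diameter at most $\tau r/10$. We also attach to each $y_v$ one constant segment with a free end. The segments correspond to the edges of an abstract simple graph. Each ball $B(x,r(x))$ meets at most $C(k,\tau)$ of them.

A \emph{conflict} is a pair of segments which have no common vertex in this graph and are not $r$-separated. It \emph{involves} these two segments and all segments which share a vertex with them. Each segment is involved in at most $C(k,\tau)$ conflicts. So we may color the conflicts with $n=n(k,\tau)$ colors, in such a way that no segment is involved in two conflicts of the same color.

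Treat the colors in turn. For a conflict of color $j$, apply the uniformly disjoint arcs property to the current positions of its two segments. Use an accuracy $\epsilon_j$ and the scale $t=4r(x)$, where $x$ is a point on one of the two original segments. The four endpoints move by at most $\epsilon_jt$. Extend the other segments at these vertices to the new endpoints by curves of diameter at most $L\epsilon_jt$. Each segment involved stays within $L\epsilon_jt$ of its previous position, and the two segments of the conflict are now at least $\epsilon_j't$ apart.

Choose $\epsilon_1,\dots,\epsilon_n$ successively, so small that
\[
100L\sum_i\epsilon_i\leq\tau\qquad\text{and}\qquad100L\sum_{i>j}\epsilon_i\leq\epsilon_j'\quad\text{for all }j.
\]
Then later moves destroy at most half of any separation achieved earlier. At the end, any two segments without a common vertex are $\tau'r$-separated, where $\tau'=\tau'(k,\tau)$. Let $D_v$ be the union of the segments at $v$, and let $D_e$ be the union of the segments of $e$ other than its first and last.
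\end{proof}

\subsection{Refining a drawing}
Let $\Gamma^{(K)}$ be obtained from $\Gamma$ by dividing each edge into $K$ edges. A \emph{$(K,V,W)$-projection} from a finite simple graph $\Gamma'$ to $\Gamma$ is a simplicial map $\pi:\Gamma'\to\Gamma^{(K)}$, which may collapse edges, with two properties. At most $V$ edges are mapped onto any given edge. At most $W$ vertices and edges have an image which contains any given vertex.

\begin{proposition}\label{prop:refine}
Suppose that $X$ has uniformly disjoint arcs. There is $C_0\geq2$ such that, whenever $K\geq C_0V^{1/(Q-1)}$ and $W\in\N$, there are $M\geq M_1\geq1$ and $\sigma>0$ with the following property.

Call a drawing of $\Gamma^*$ with gauge $r$ \emph{good} if it has size $M$ and $N(D_v,r)\leq M_1$ for all vertices $v$ of $\Gamma$. Given a good drawing of $\Gamma^*$ and a $(K,V,W)$-projection $\pi$ from $\Gamma'$ to $\Gamma$, there is a good drawing of $(\Gamma')^*$ with a gauge $r'$ satisfying $\sigma r\leq r'\leq r/4$. If $\pi$ maps a vertex or edge to a vertex $v$ of $\Gamma$, then its curve lies in $D_v(r/4)$. If $\pi$ maps it into the edge $e=vw$, then its curve lies in $(D_v\cup D_e\cup D_w)(r/4)$.
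\end{proposition}

\begin{proof}
\emph{Step 1: routing.} Put $\hat r=r/(100L)$. For an edge $e=vw$ of $\Gamma$, choose $x\in D_v\cap D_e$ and $x'\in D_e\cap D_w$. Apply Lemma \ref{lem:tube} to $\{x\},D_e,\{x'\}$ with the gauge $\hat r$. This gives a tube $T_1,\dots,T_m$ with $m\lesssim M$. Choose indices $1=i_0\leq\dots\leq i_K=m$ with $i_j-i_{j-1}\leq m/K+1$. To the $j$th small edge of $e$ assign a cable with $V$ strands in the tube $T_{i_{j-1}},\dots,T_{i_j}$.

To each vertex $u$ of $\Gamma^{(K)}$ assign a \emph{station} $S_u$. It is $D_u$ if $u$ is a vertex of $\Gamma$, and it is $T_{i_j}$ if $u$ is the $j$th interior vertex of $e$. Place all vertices of $\Gamma'$ over $u$ at one point of $S_u$, and represent collapsed edges by constant curves. Give each edge of $\Gamma'$ over a small edge $uu'$ its own strand of the corresponding cable. Extend this strand to the prescribed endpoints by curves in $S_u(r/10)$ and $S_{u'}(r/10)$. This is possible by the LLC property, since the stations are curves.

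The curves $D_v$ are pairwise $r$-separated, and so are the curves $D_e$. By doubling, each ball $B(x,r(x))$ therefore meets at most $k\lesssim KW$ of the points and curves just constructed. Apply Lemma \ref{lem:position} with $\tau=\sigma_V\delta/(10^5L)$. We obtain curves $D'_b$, $b\in(\Gamma')^*$, with the stated inclusions. The constant $\tau'$ depends on $K,V,W$, but not on $M$ or $M_1$.

\emph{Step 2: the gauge.} Let $d_*(y)$ be the minimum of $\max\{d(y,D'_b),d(y,D'_{b'})\}$ over all distinct non-adjacent $b,b'$, and let $d_*=\infty$ if there are no such pairs. Put $r'=\min\{r,d_*\}/100$. This is a gauge with $r'\gtrsim\tau'r$, and the curves $D'_b$ form a drawing with this gauge. The curve of a vertex of $\Gamma'$ lies in a single ball $B(y,r(y))$. So it is covered by at most $M_1:=C(\tau')$ balls of the new gauge. The same holds for collapsed edges.

\emph{Step 3: the size.} Let $b$ be an edge of $\Gamma'$ over a small edge of $e$. Let $\gamma$ be its strand, and let $s$ be the gauge of its cable. Let $R$ be the union of the sets $S_u(r)$ over the $K+1$ vertices $u$ on $e$. Then $N(R,r')\leq C(\tau')(2M_1+K)$.

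Let $y\in D'_b\setminus R$. Then $y\in B(y',\tau r(y'))$ for some $y'\in\gamma$ which lies in none of these $K+1$ sets $S_u(r/2)$. In particular, $y'\in T_i(\omega\hat r)$ for an index $i$ which differs by at least $2$ from each $i_j$. Consider the other points and curves of Step 1, before Lemma \ref{lem:position} was applied.
\begin{itemize}
\item The other strands of the same cable are at least $s(y')$ from $y'$.
\item The strands of the other cables along $e$ are at least $\delta\hat r(y')/3$ from $y'$, by \eqref{eq:sep}.
\item Everything else lies in $S_u(r/10)$ for some $u$ on $e$, or in $D_a(r/4)$ for some $a\neq e$ not adjacent to $e$ in $\Gamma^*$. It is therefore at least $r(y')/3$ from $y'$.
\end{itemize}
By the choice of $\tau$, it follows that $d(y,D'_{b'})\gtrsim s(y)$ for all $b'\neq b$. Hence $r'\gtrsim s$ on $D'_b\setminus R$, and this set lies in $\gamma(s)$. Proposition \ref{prop:cable} now gives
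\[
N(D'_b,r')\leq C\Big(\frac MK+1\Big)V^{1/(Q-1)}+C(\tau')(2M_1+K),
\]
where $C\geq1$ depends only on $X$. With $C_0=2C$, the right side is at most $M$ for all large $M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:universal}}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
We may replace $Z$ by a quasisymmetric copy. So assume that $\diam Z\leq1$ and that the Assouad dimension of $Z$ is less than some $P\in(1,Q)$. We still have $\dim_N(Z)\leq1$ by \cite{LS}; let $c$ be the constant of Definition \ref{def:nagata}. In this proof implicit constants may depend on $Z$ and $P$. They do not depend on $n$, or on the small parameter $h>0$ chosen below.

\emph{Step 1: graphs.} For $n\geq0$, partition $Z$ into non-empty pieces of diameter at most $ch^n$, so that each set of diameter at most $h^n$ meets at most two pieces. For $n=0$ use the single piece $Z$. Let $\Gamma_n$ be the graph whose vertices are the pieces, where two pieces are adjacent if they contain points at distance at most $h^n$. For $\lambda\geq1$, a ball of radius $\lambda h^n$ is covered by $\lesssim\lambda^P$ sets of diameter at most $h^n$, and so it meets $\lesssim\lambda^P$ pieces. In particular $\Gamma_n$ is finite and has degree $\lesssim1$.

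For a piece $Y$ let $\varphi_Y(z)=\max\{0,1-4h^{-n}d(z,Y)\}$. The sum of these functions is at least one. If $d(z,z')<h^n/4$, then every piece whose function is non-zero at $z$ or at $z'$ meets $B(z,h^n/2)$. So there are at most two such pieces, and if there are two they are adjacent. Dividing the functions $\varphi_Y$ by their sum thus defines a map $g$ from $Z$ to the geometric realization of $\Gamma_n$, with edges of length one. If $d(z,z')<h^n/4$, then $g(z)$ and $g(z')$ coincide or lie on one closed edge, at distance at most $12h^{-n}d(z,z')$.

\emph{Step 2: projections.} Choose a point in each piece of generation $n+1$, and apply $g$ to it. For small $h$, each edge of $\Gamma_{n+1}$ is then sent to a point, or to an interval of length at most $C_2h$ in an edge of $\Gamma_n$. Here $C_2=12(2c+1)$. The number of vertices and edges of $\Gamma_{n+1}$ whose image meets a given vertex or closed edge is $\lesssim h^{-P}$.

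Let $K=\lfloor1/(3C_2h)\rfloor\geq2$. Identify an edge of $\Gamma_n$ with $[0,1]$, and consider the $2K$ points $j/(2K+1)$, $1\leq j\leq2K$. Each of our intervals contains at most one of them. So we can select $K$ of these points, each of which lies in $\lesssim h^{-P}/K\lesssim h^{1-P}$ intervals.

If a vertex of $\Gamma_{n+1}$ is sent to $u\in[0,1]$, let $\pi$ map it to the $j$th vertex of the subdivided edge, where $j\in\{0,\dots,K\}$ is the number of selected points in $[0,u]$. Vertices which are sent to a vertex of $\Gamma_n$ stay there. Then $\pi$ is a $(K,V,W)$-projection from $\Gamma_{n+1}$ to $\Gamma_n$, with $V\lesssim h^{1-P}$ and $W\lesssim h^{-P}$ independent of $n$. Since $P<Q$,
\[
\frac{V^{1/(Q-1)}}{K}\lesssim h^{1-\frac{P-1}{Q-1}}\longrightarrow0\qquad\text{as }h\to0.
\]
Fix $h<1/(4c)$ so small that $K\geq C_0V^{1/(Q-1)}$.

\emph{Step 3: the embedding.} Draw the single vertex of $\Gamma_0$ as a point, with gauge $1/100$. By Lemma \ref{lem:dap} we can apply Proposition \ref{prop:refine} repeatedly. This gives good drawings of all the graphs $G_n=\Gamma_n^*$.

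Let $a_n(z)$ be the piece containing $z$. For a vertex $v$ of $\Gamma_{n+1}$, let $p(v)$ be the vertex or open edge of $\Gamma_n$ which contains $\pi(v)$. For an edge of $\Gamma_{n+1}$, use one of its endpoints. Condition (1) of Lemma \ref{lem:limit} is part of Proposition \ref{prop:refine}. Since $\pi$ is simplicial,
\[
|p(b)-p(b')|\leq\frac{|b-b'|+2}{K}+2.
\]
The point chosen in the piece $a_{n+1}(z)$ is within $ch^{n+1}<h^n/4$ of $z$, so $\varphi_{a_n(z)}$ does not vanish there. Hence $|p(a_{n+1}(z))-a_n(z)|\leq2$, and condition (2) holds. Condition (3) follows from the definition of $\Gamma_n$. Lemma \ref{lem:limit} completes the proof.
\end{proof}

\subsection{Proofs of the corollaries}
We use the theorem of Buyalo and Lebedeva \cite{BL} that the Nagata dimension of a compact locally self-similar space equals its topological dimension. It applies to the Menger sponge and to boundaries of hyperbolic groups.

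\begin{proof}[Proof of Corollary \ref{cor:menger}]
The sponge is $Q$-CLP \cite{BK}. It contains $C\times C\times[0,1]$, where $C$ is the middle thirds Cantor set. So $Q\geq1+\log4/\log3>2$ by Example \ref{ex:product}, and the conditions are sufficient by Theorem \ref{thm:universal}. They are necessary because the sponge has Nagata dimension one, and because both $\dim_N$ and $\dim_{CA}$ are monotone under quasisymmetric embeddings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loewner}]
The boundaries of right-angled Fuchsian buildings carry Ahlfors $P$-regular $P$-Loewner metrics, for a set of $P$ which is dense in $(1,\infty)$ \cite{Bou,BP}. They are boundaries of hyperbolic groups and have topological dimension one. So Theorem \ref{thm:universal} applies to them whenever $P<Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
The boundary of a hyperbolic group is quasiself-similar \cite{BK}. Thus Theorems \ref{thm:product} and \ref{thm:universal} give quasisymmetric embeddings of the relevant boundaries into $\partial G$. Their domains are uniformly perfect, so the distortion functions can be taken of power type \cite[Theorem 11.3]{Hei}. Such an embedding between boundaries of visual geodesic hyperbolic spaces is induced by a quasi-isometric embedding \cite{BS}.
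\end{proof}

\end{document}
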